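\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\newcommand{\sG}{\mathcal G}
\newcommand{\sR}{\mathcal R}
\newcommand{\sT}{\mathcal T}
\newcommand{\sU}{\mathcal U}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\RG}{R\Gamma}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Connectedness and Lefschetz theorems for ample vector bundles}
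\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper is about subvarieties of the total space of an ample vector bundle
$E$ of rank $r$. We prove that an irreducible closed subvariety of dimension
greater than $r$ meets the graph of every section of $E$ in a nonempty connected
set. In particular, symmetric degeneracy loci of positive expected dimension are
connected for every value of the rank, as Fulton and Lazarsfeld conjectured.
These results hold in every characteristic and come from a vanishing theorem for
perverse sheaves on $E$. As further applications, we obtain Lefschetz theorems
for symmetric degeneracy loci, and we extend the Fulton--Hansen theorem to every
section of a projective bundle whose normal bundle is ample.
\end{abstract}

\section{Introduction}

Let $E$ be a vector bundle of rank $r$ over a projective variety $X$ of dimension
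$n$. Following Hartshorne (\cite{Har}), one calls $E$ ample when
$\sO_{\P(E^*)}(1)$ is ample. Sommese proved in \cite{So} that the zero locus of a
section of such a bundle satisfies the Lefschetz theorem in cohomology. In
\cite{FL1}, Fulton and Lazarsfeld proved that a degeneracy locus of a map $F\to
F'$ is connected if $F^*\otimes F'$ is ample and the expected dimension is
positive, and they conjectured the same for symmetric and skew-symmetric maps.
To state the symmetric case, let $F$ be a vector bundle of rank $e$, let $L$ be a
line bundle and let $u:S^2F\to L$ be a symmetric bilinear form. The locus
$$D_\rho(u)=\{x\in X:\ \operatorname{rank}u_x\le\rho\}$$
has expected codimension $c=\binom{e-\rho+1}{2}$. The conjecture says that
$D_\rho(u)$ is connected whenever $X$ is irreducible, $(S^2F)^*\otimes L$ is ample
and $n>c$. Tu proved in \cite{Tu} the skew-symmetric case and the symmetric case
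with $\rho$ even. For odd $\rho$, Harris and Tu (\cite{HT}) obtained
connectedness under the stronger hypothesis $n-c\ge e-\rho$. To our knowledge the
remaining range has been open since then. On the other hand, nonemptiness is
well understood: by \cite{FL3}, a section of an ample bundle of rank $r$ meets
every cone of dimension at least $r$. For related results, see \cite{De},
\cite{Gr} and \cite{La}, and for recent work on the positivity of Schur classes,
see \cite{LS} and \cite{LZ}.

The difficulty lies in using ampleness alone. If $E$ is globally generated, one
can move the section, and if $E$ is Griffiths-positive, one can apply Morse theory
to its norm. An ample bundle need have neither property. Du and Xie (\cite{DX})
found ample bundles with no Griffiths-semipositive metric, and Liu and Wan
(\cite{LW}) showed that Finsler metrics do not repair this.

Our argument resembles the one by which Liu, Sun and Yang (\cite{LSY}), building on
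Berndtsson (\cite{Be}), obtain Nakano-positivity and vanishing theorems for
$S^kE\otimes\det E$. They put no metric on $E$. They take a direct image from a
projective bundle, control the error term by an estimate on each fiber, and use
the positivity of $\sO_{\P(E^*)}(1)$ for the rest. Our proof has similar steps for
constructible sheaves, with Artin's vanishing theorem in place of H\"ormander's
estimate. None of the theorems of \cite{LSY}
is needed.

We work over an algebraically closed field of any characteristic. The results
hold for bundles which are $k$-ample in the sense of Sommese (see Section 2), the
ample case being $k=0$. The letter $E$ also denotes the total space.

\begin{theorem}\label{main}
Let $E$ be a $k$-ample vector bundle of rank $r$ over a projective variety $X$, and
let $s$ be a section of $E$. Let $f:W\to E$ be a proper morphism with $W$
irreducible, and put $Z=f^{-1}(s(X))$ and $\delta=\dim f(W)-r-k$.
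\begin{enumerate}
\item If $\delta\ge0$, then $Z$ is nonempty. If $\delta\ge1$, then $Z$ is connected.
\item If $\delta\ge1$ and $W$ is normal, then $\pi_1^{\text{\rm\'et}}(Z)\to
\pi_1^{\text{\rm\'et}}(W)$ is surjective.
\item If $\delta\ge1$ and $f$ is finite, then $Z\setminus T$ is connected for every
closed subset $T\subset Z$ with $\dim T<\delta-1$.
\end{enumerate}
\end{theorem}

\noindent The variety $W$ need not be a cone, and no assumption is made on its
singularities or on the dimension of $Z$. Taking for $W$ the variety of forms of
rank at most $\rho$, we settle the conjecture.

\begin{theorem}\label{sym}
Let $X$ be an irreducible projective variety of dimension $n$, and let
$u:S^2F\to L$ be a symmetric bilinear form on a bundle of rank $e$. Assume that
$(S^2F)^*\otimes L$ is $k$-ample. If $0\le\rho<e$ and
$$n>\binom{e-\rho+1}{2}+k,$$
then $D_\rho(u)$ is nonempty and connected. If moreover $X$ is normal, then
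$\pi_1^{\text{\rm\'et}}(D_\rho(u))\to\pi_1^{\text{\rm\'et}}(X)$ is surjective.
\end{theorem}

\noindent The bound is sharp (Example \ref{sharp}). The parity of $\rho$ plays no
role in the proof, which applies to any degeneracy condition given by an
irreducible subvariety (Corollary \ref{orbit}). Both theorems are consequences
of the following vanishing theorem.

\begin{theorem}\label{van}
Let $E$ be a $k$-ample vector bundle of rank $r$ over a projective variety $X$, and
let $s$ be a section of $E$. For every $M\in\pD^{\ge0}(E)$, in particular for every
perverse sheaf on $E$, the restriction map
$$H^i(E,M)\longrightarrow H^i(X,s^*M)$$
is bijective for $i<-r-k$ and injective for $i=-r-k$.
\end{theorem}

\noindent Sommese's theorem is the case of a constant sheaf on the zero section.
Other choices of $M$ give Lefschetz theorems for degeneracy loci. Debarre
(\cite{De}) proved such theorems for general and skew-symmetric maps, and we state
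the symmetric case.

\begin{theorem}\label{lef}
In Theorem \ref{sym}, let $X$ be a complex projective manifold and put
$\delta=n-\binom{e-\rho+1}{2}-k$.
\begin{enumerate}
\item The map $H^i(X,\Q)\to H^i(D_\rho(u),\Q)$ is bijective for $i\le\min\{2,\delta-1\}$.
\item Let $C_\rho^\circ\subset(S^2F)^*\otimes L$ be the manifold of forms of rank exactly
$\rho$, and embed $X$ in $(S^2F)^*\otimes L$ by $u$. If $D_{\rho-1}(u)$ is empty,
then $H_i(C_\rho^\circ,D_\rho(u);\Z)=0$ for $i\le\delta$.
\end{enumerate}
\end{theorem}

Fulton and Hansen (\cite{FH}) proved that the diagonal of $\P^r\times\P^r$ has
connected preimage under any morphism from a complete irreducible variety whose
image has dimension greater than $r$. The diagonal cannot be replaced by an
arbitrary submanifold with ample normal bundle (see \cite{FL2}). We show that it
can be replaced by any section of a projective bundle with ample normal bundle.

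\begin{theorem}\label{fh}
Let $V$ be a vector bundle of rank $r+1$ over a projective variety $X$, and let
$\Sigma\subset\P(V)$ be a section whose normal bundle is ample. If $W$ is complete and
irreducible and $f:W\to\P(V)$ satisfies $\dim f(W)>r$, then $f^{-1}(\Sigma)$ is
connected or empty.
\end{theorem}

Two classical devices enter the proofs. The affine bundle of hyperplanes missing a
section is the one behind \cite{So} and \cite{FL1}. The direct image in Section 3
is a relative form of Brylinski's Radon transform (\cite{Br}), and the fiberwise
use of Artin's theorem is the standard way to estimate that transform (see also
\cite{KW}). The new point is to remove some hyperplanes in advance, so that the
transform has no cohomology supported where $\sO(1)$ fails to be positive.

\section{Background material}

A variety is a reduced separated scheme of finite type, not necessarily
irreducible. We write $\P(V)$ for the bundle of lines in $V$. Thus a section of
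$\sO_{\P(E^*)}(m)$ is a function on $E^*$ which is homogeneous of degree $m$ on the
fibers. All vector bundles have positive rank.

\begin{definition}[\cite{So}]
A vector bundle $E$ over a projective variety is \emph{$k$-ample} if, for some $m>0$,
the bundle $\sO_{\P(E^*)}(m)$ is globally generated and the fibers of the resulting
morphism have dimension at most $k$.
\end{definition}

\noindent This property is preserved by pull-back under finite morphisms, and
$0$-ample means ample.

Let $\Lambda=\Z/\ell$, where $\ell$ is a prime invertible in the ground field, and let
$D(T)$ be the bounded derived category of constructible \'etale sheaves of
$\Lambda$-modules on a variety $T$. Over $\C$ one may instead use the classical
topology, algebraically constructible sheaves and any field $\Lambda$. The arguments
are the same in both settings. All functors are derived, and Tate twists are
omitted. We denote by $\pD^{\ge a}(T)$ the complexes whose perverse cohomology, for
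the middle perversity, vanishes in degrees less than $a$.

The facts we need are collected in the next lemma. See \cite[4.1.2, 4.2.4,
4.2.5]{BBD} and \cite[Chapter III]{KW}, or \cite[Chapters 3 and 5]{Di} for the
classical topology.

\begin{lemma}\label{facts}
Let $g:T\to T'$ be a morphism of varieties.
\begin{enumerate}
\item \textup{(Artin)} If $g$ is affine, then $g_!$ maps $\pD^{\ge a}$ to $\pD^{\ge a}$. In
particular, if $T$ is affine and $N\in\pD^{\ge a}(T)$, then $H^i_c(T,N)=0$ for $i<a$.
\item If the fibers of $g$ have dimension at most $d$, then $g_*$ maps $\pD^{\ge a}$ to
$\pD^{\ge a-d}$.
\item If $g$ is smooth of relative dimension $d$, then $g^!=g^*[2d]$, and $g^*$ maps
$\pD^{\ge a}$ to $\pD^{\ge a+d}$.
\item If $g$ is a locally trivial bundle of affine spaces, then the counit
$g_!g^!\to\operatorname{id}$ is an isomorphism.
\item If $T$ is a local complete intersection of pure dimension $m$, then
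$\Lambda_T[m]$ is perverse.
\end{enumerate}
\end{lemma}

\noindent We also use proper base change and its dual form, which says that direct
images $g_*$ commute with the functor $h^!$ of any base change $h$.

\section{Direct image formulas}

No positivity is assumed in this section. Let $X$ be a projective variety and let
\begin{equation}\label{ext}
0\longrightarrow\sO_X\longrightarrow V\longrightarrow E\longrightarrow0
\end{equation}
be an exact sequence of vector bundles, with $E$ of rank $r$. Denote by $v_0$ the
section of $V$ given by the first map. It defines a section $\Sigma$ of the
projective bundle $\pi:P=\P(V)\to X$, with normal bundle $E$. Let
$$q:A=\{\xi\in V^*:\ \xi(v_0)=1\}\longrightarrow X.$$
This is a bundle of affine spaces of dimension $r$. A point $\xi\in A_x$ defines a
hyperplane $H_\xi=\P(\ker\xi)$ in $P_x$, which does not meet $\Sigma$.

Let $a$ and $b$ be the projections of $P\times_XA$ to $P$ and to $A$. We set
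$$H=\{([v],\xi):\ \xi(v)=0\},\qquad U=(P\times_XA)\setminus H,$$
and we indicate restrictions of $a$ and $b$ by subscripts. The morphism $b_H$ is
proper. The morphism $b_U$ is affine, since $U$ is the complement of a family of
hyperplanes. If $v$ is not proportional to $v_0$, the equations $\xi(v_0)=1$ and
$\xi(v)=0$ are independent. Hence $a_H$ has image $P\setminus\Sigma$, and it is a bundle of
affine spaces of dimension $r-1$ over this image.

Now fix a complete subvariety $B\subset A$, which may be empty. Let $h:B\to A$ and
$j:A\setminus B\to A$ be the inclusions. The map $\beta=q\circ h:B\to X$ is affine and proper,
hence finite. The set
\begin{equation}\label{PB}
P_B=P\setminus\bigcup_{\xi\in B}H_\xi
\end{equation}
is an open neighborhood of $\Sigma$. Let $\iota:P_B\to P$ be its inclusion. Given $M\in
D(P_B)$, we put
$$K=\iota_*M,\qquad G=\pi_*K,\qquad \sU=(b_U)_!\,a_U^*K,\qquad \sR=(b_H)_*\,a_H^*K.$$
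By proper base change, $b_*a^*K=q^*G$. The decomposition of $P\times_XA$ into $U$ and
$H$ therefore gives a distinguished triangle on $A$,
\begin{equation}\label{tri}
\sU\longrightarrow q^*G\longrightarrow\sR\xrightarrow{\ +1\ }.
\end{equation}
We shall apply to it the triangulated functor
$$\Theta(N)=\RG_c(A,\,j_*j^*N),\qquad N\in D(A).$$
Since $B$ is complete, the triangle $h_*h^!N\to N\to j_*j^*N$ gives
\begin{equation}\label{theta}
\RG(B,h^!N)\longrightarrow\RG_c(A,N)\longrightarrow\Theta(N)\xrightarrow{\ +1\ }.
\end{equation}

\begin{lemma}\label{radon}
We have $h^!\sR=0$ and $\Theta(\sR)\cong\RG_c(P\setminus\Sigma,K)[2-2r]$.
\end{lemma}

\begin{proof}
The morphism $a_H:H\to P$ is smooth of relative dimension $r-1$, so
$a_H^*K=a_H^!K[2-2r]$. Let $H_B=b_H^{-1}(B)$, with projections $a':H_B\to P$ and
$b':H_B\to B$. By base change,
$$h^!\sR=b'_*\,a'^{\,!}K[2-2r].$$
By (\ref{PB}), the preimage of $P_B$ under $a'$ is empty. A second base change
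gives $a'^{\,!}\iota_*M=0$, and so $h^!\sR=0$. Now (\ref{theta}) and Lemma
\ref{facts}(4) yield
$$\Theta(\sR)\cong\RG_c(A,\sR)=\RG_c(H,a_H^!K)[2-2r]\cong\RG_c(P\setminus\Sigma,K)[2-2r].\qedhere$$
\end{proof}

Let $\sC$ be the cone of the map
\begin{equation}\label{tau}
\tau:\RG(B,\beta^!G)\longrightarrow\RG(X,G)
\end{equation}
induced by the counit $\beta_!\beta^!G\to G$.

\begin{lemma}\label{const}
We have $\Theta(q^*G)\cong\sC[-2r]$.
\end{lemma}

\begin{proof}
Apply (\ref{theta}) to $N=q^!G=q^*G[2r]$. The first term is $\RG(B,\beta^!G)$. By Lemma
\ref{facts}(4) and the completeness of $X$, the counit of $q$ identifies the
second term with $\RG(X,G)$. The counit of $\beta$ is the composite of the counits of $h$
and $q$, so the first map is $\tau$.
\end{proof}

Applying $\Theta$ to (\ref{tri}) and using the two lemmas, we obtain:

\begin{theorem}\label{formula}
For every $i$ there is an exact sequence
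$$H^{i-2}(\sC)\longrightarrow H^i_c(P\setminus\Sigma,K)\longrightarrow H^{i+2r-1}(\Theta(\sU)).$$
\end{theorem}

\noindent The middle group measures the effect of restricting to $\Sigma$. Indeed, $P$ is
complete, so there is an exact sequence
\begin{equation}\label{les}
H^i_c(P\setminus\Sigma,K)\to H^i(P_B,M)\to H^i(\Sigma,M|_\Sigma)\to H^{i+1}_c(P\setminus\Sigma,K).
\end{equation}

\section{Positivity and vanishing theorems}

The variety $A$ is the complement of the divisor $\P(E^*)$ in $\P(V^*)$, and the
normal bundle of this divisor is $\sO_{\P(E^*)}(1)$. We use the positivity of this
line bundle to map $A$ properly to an affine variety. Such a map removes the last
term in Theorem \ref{formula}.

\begin{proposition}\label{estimate}
Suppose that $\phi:A\to Y$ is a proper morphism to an affine variety, and that the fibers
of $\phi\circ j:A\setminus B\to Y$ have dimension at most $k$. If $M\in\pD^{\ge0}(P_B)$, then
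$$H^{i-2}(\sC)\longrightarrow H^i_c(P\setminus\Sigma,K)$$
is surjective for $i\le-r-k$.
\end{proposition}

\begin{proof}
By Lemma \ref{facts}(2), $K\in\pD^{\ge0}$. The morphism $a_U$ is smooth of relative
dimension $r$, so $a_U^*K\in\pD^{\ge r}$. Since $b_U$ is affine, Artin's theorem gives
the fiberwise estimate
$$\sU\in\pD^{\ge r}(A).$$
By Lemma \ref{facts}(2) again, $(\phi\circ j)_*j^*\sU\in\pD^{\ge r-k}(Y)$. Since $\phi$ is proper,
$$\Theta(\sU)=\RG_c\bigl(Y,(\phi\circ j)_*j^*\sU\bigr).$$
Artin's theorem on $Y$ shows that $H^d(\Theta(\sU))=0$ for $d<r-k$. If $i\le-r-k$, then
$i+2r-1<r-k$, and Theorem \ref{formula} applies.
\end{proof}

\subsection{Vector bundles}

Here we take $V=E\oplus\sO_X$. Then $A=E^*$, and we let $B$ be its zero section. The
hyperplanes $H_\xi$ with $\xi\in B$ are the hyperplanes at infinity. Hence $P_B=E$, and $\Sigma$
is the zero section of $E$.

\begin{lemma}\label{split}
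If $E$ is $k$-ample, there is a proper morphism $\phi:E^*\to\A^N$ whose restriction to
$E^*\setminus B$ has fibers of dimension at most $k$.
\end{lemma}

\begin{proof}
Let $\phi_1,\dots,\phi_N$ be sections which generate $\sO_{\P(E^*)}(m)$ and define a morphism
with fibers of dimension at most $k$. As functions on $E^*$, their common zero
set is $B$. So $\phi=(\phi_1,\dots,\phi_N)$ extends to a morphism
$$\P(E^*\oplus\sO_X)\longrightarrow\P^N,\qquad[\xi:t]\longmapsto[\phi(\xi):t^m],$$
under which the preimage of $\A^N$ is $E^*$. Thus $\phi$ is proper. For $y\ne0$, the
fiber $\phi^{-1}(y)$ maps with finite fibers to the fiber of $\P(E^*)\to\P^{N-1}$ over
$[y]$. Its dimension is therefore at most $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
Translation by $s$ is an automorphism of the variety $E$, so we may assume $s=0$.
The map $\beta$ is an isomorphism, hence $\sC=0$. By Proposition \ref{estimate} and Lemma
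\ref{split}, $H^i_c(P\setminus\Sigma,K)=0$ for $i\le-r-k$. The theorem follows from
(\ref{les}).
\end{proof}

\begin{corollary}\label{lci}
Let $E$ and $s$ be as in Theorem \ref{van}, and let $W$ be a local complete
intersection of pure dimension $m$. Let $f:W\to E$ be a quasi-finite morphism which
is finite over a neighborhood of $s(X)$, and put $Z=f^{-1}(s(X))$. Then
$H^i(W,\Lambda)\to H^i(Z,\Lambda)$ is bijective for $i<m-r-k$ and injective for $i=m-r-k$. Over
$\C$, we have $H_i(W,Z;\Z)=0$ for $i\le m-r-k$.
\end{corollary}

\begin{proof}
By Lemma \ref{facts}(2) and (5), Theorem \ref{van} applies to $M=f_*\Lambda[m]$. Proper
base change over the given neighborhood identifies $H^{i-m}(X,s^*M)$ with
$H^i(Z,\Lambda)$. Over $\C$ this shows that $H^i(W,Z;\Lambda)=0$ for $i\le m-r-k$ and every field
$\Lambda$. The groups $H_i(W,Z;\Z)$ are finitely generated, so the last assertion follows
from the universal coefficient theorem.
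\end{proof}

\subsection{Projective bundles}

When (\ref{ext}) does not split, the subvariety $B$ is chosen as follows.

\begin{lemma}\label{nonsplit}
If $E$ is ample, there are a complete subvariety $B\subset A$ and a proper morphism
$\phi:A\to\A^N$ whose restriction to $A\setminus B$ has finite fibers. Moreover, only finitely
many fibers of $\beta:B\to X$ have more than one point.
\end{lemma}

\begin{proof}
Let $\Delta=\P(E^*)\subset\P(V^*)$. The line bundle $\sO(\Delta)|_\Delta$ is ample, so
$H^1(\Delta,\sO(m\Delta)|_\Delta)=0$ for large $m$. The maps
$$H^1\bigl(\P(V^*),\sO((m-1)\Delta)\bigr)\longrightarrow H^1\bigl(\P(V^*),\sO(m\Delta)\bigr)$$
are then surjective, and for dimension reasons they are eventually bijective. Hence,
for large $m$, all sections of $\sO(m\Delta)|_\Delta$ extend, and $\sO(m\Delta)$ is globally
generated. It defines a morphism $\psi:\P(V^*)\to\P^N$ with $\psi^{-1}(\A^N)=A$, which is
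finite on $\Delta$. The set of points with a positive-dimensional fiber is closed in
$\P^N$ and contained in $\A^N$, so it is finite. We take for $B$ its preimage and put
$\phi=\psi|_A$.

Suppose that infinitely many fibers of $\beta$ have more than one point. Then there is
a nonconstant morphism $(\xi_1,\xi_2):\Gamma\to B\times_XB$ from a smooth complete connected
curve, with $\xi_1\ne\xi_2$. The induced map $g:\Gamma\to X$ is finite, so $g^*E$ is ample. But
$\xi_1-\xi_2$ is a nonzero homomorphism $g^*E\to\sO_\Gamma$. Its image is a quotient line bundle
of degree at most $0$, which is impossible.
\end{proof}

\section{Connectedness theorems}

To pass from cohomology to connectedness, we use the lowest cohomology sheaf of a
direct image from a smooth open set.

\begin{lemma}\label{lowest}
Let $f:W\to T$ be a finite morphism, with $W$ irreducible of dimension $m$. Let
$\nu:W^\circ\to W$ be the inclusion of a nonempty smooth open subset, and put
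$N=f_*\nu_*\Lambda[m]$. Then $N\in\pD^{\ge0}(T)$. For a closed subset $S\subset T$, consider the
restriction map
$$H^{-m}(T,N)\longrightarrow H^{-m}(S,N|_S).$$
If it is injective, then $f^{-1}(S)$ is nonempty. If it is surjective, then
$f^{-1}(S)$ is connected or empty.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{facts}(2) and (5). The source of the
map is $H^0(W^\circ,\Lambda)=\Lambda$. Put $Z=f^{-1}(S)$. By proper base change, the target is
$H^0(Z,(R^0\nu_*\Lambda)|_Z)$. It vanishes if $Z$ is empty. Since $W^\circ$ is dense, $\Lambda_W$ is a
subsheaf of $R^0\nu_*\Lambda$, so the target contains $H^0(Z,\Lambda)$. If the map is
surjective, then $\dim H^0(Z,\Lambda)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{(1)} Let $W\to W'\to E$ be the Stein factorization of $f$. The first map is
proper and surjective with connected fibers. So we may replace $W$ by $W'$ and
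assume that $f$ is finite. Then $m=\dim W=r+k+\delta$. Apply Theorem \ref{van} to the
complex $N$ of Lemma \ref{lowest}, in degree $-m$. The restriction to $s(X)$ is
injective if $\delta\ge0$ and bijective if $\delta\ge1$.

\textbf{(2)} A connected finite \'etale cover of $W$ is normal, hence irreducible. By
(1), the preimage of $Z$ in every such cover is connected. This is equivalent to
the surjectivity of $\pi_1^{\text{\rm\'et}}(Z)\to\pi_1^{\text{\rm\'et}}(W)$.

\textbf{(3)} The variety $Z$ is finite over $X$. It is locally cut out in $W$ by $r$
equations, so each of its components has dimension at least $\delta$. Suppose that
$Z\setminus T$ is the disjoint union of two nonempty open sets $O_1$ and $O_2$. Embed $X$ in
a projective space, let $X'$ be a general linear section of codimension $\delta-1$, and
let $W'$ be the preimage of $X'$ in $W$. Then $W'$ misses $T$ and meets both $O_1$ and
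$O_2$, so $Z\cap W'$ is disconnected. On the other hand, the image of $W$ in $X$ has
dimension at least $\dim W-r>\delta-1$. By Bertini's theorem (\cite[6.3 and 6.10]{J}),
$W'$ is irreducible of dimension $r+k+1$. This contradicts (1) for $W'\to E|_{X'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fh}]
After twisting $V$ by a line bundle, we are in the situation (\ref{ext}) with $E$
ample. Choose $B$ and $\phi$ by Lemma \ref{nonsplit}. As above, we may assume that $f$ is
finite, and we put $m=\dim W>r$. If $f(W)$ misses $P_B$, then $f^{-1}(\Sigma)$ is empty.
Otherwise let $W^\circ$ be the smooth locus of $f^{-1}(P_B)$, and let $K=f_*\nu_*\Lambda[m]$. Then
$K=\iota_*M$ with $M=K|_{P_B}\in\pD^{\ge0}$. By Lemma \ref{lowest} and (\ref{les}), it
suffices to prove that $H^{1-m}_c(P\setminus\Sigma,K)=0$. Since $1-m\le-r$, Proposition
\ref{estimate} with $k=0$ reduces this to
\begin{equation}\label{goal}
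H^{-m-1}(\sC)=0.
\end{equation}

Let $g=\pi\circ f\circ\nu:W^\circ\to X$. The complex $G=g_*\Lambda[m]$ has no cohomology sheaves in
degrees less than $-m$, and in degree $-m$ it has $\sG=R^0g_*\Lambda$. Hence $H^{-m-1}(\sC)$
is the kernel of $H^{-m}(\tau)$. Since $\beta$ is finite, adjunction identifies $\tau$ with the
map $R\Hom(\beta_*\Lambda,G)\to R\Hom(\Lambda,G)$ induced by $\Lambda\to\beta_*\Lambda$. Let $\sT$ be the cokernel of
$\Lambda\to\beta_*\Lambda$. Then
$$H^{-m-1}(\sC)=\ker\bigl(\Hom(\beta_*\Lambda,\sG)\to\Hom(\Lambda,\sG)\bigr)=\Hom(\sT,\sG).$$
By Lemma \ref{nonsplit}, $\sT$ has finite support. Since $m>r$, the map $g$ is not
constant, so the preimage under $g$ of a finite set is nowhere dense. A locally
constant function which vanishes on a dense set is zero. Therefore $\sG$ has no
nonzero local section with finite support, and (\ref{goal}) follows.
\end{proof}

\begin{remark}
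The preimage in Theorem \ref{fh} can be empty, as the hyperplane at infinity in
$\P(E\oplus\sO_X)$ shows. If $f(W)$ meets $P_B$ and $\dim f(W)\ge r$, it is nonempty: in the
proof above $H^{-m-2}(\sC)=0$, so $H^{-m}_c(P\setminus\Sigma,K)=0$ and Lemma \ref{lowest}
applies. For the Euler sequence on $X=\P^r$, the bundle $V=\sO(1)^{\oplus(r+1)}$ is ample,
so $A$ is affine and we may take $B$ empty. Here $P=\P^r\times\P^r$ and $\Sigma$ is the diagonal, and
we recover the theorem of \cite{FH}.
\end{remark}

\section{Applications to degeneracy loci}

Theorem \ref{main} applied to a closed immersion gives:

\begin{corollary}\label{orbit}
Let $E$ be a $k$-ample vector bundle over an irreducible projective variety $X$ of
dimension $n$, and let $C\subset E$ be an irreducible closed subvariety of codimension
$c$. For every section $s$, the locus $s^{-1}(C)$ is nonempty if $n\ge c+k$ and
connected if $n>c+k$.
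\end{corollary}

\noindent For example, $E$ may be associated to a representation of a connected
algebraic group, and $C$ to the closure of an orbit. This covers the loci of
\cite{FL1} and \cite{Tu} at once.

From now on $E=(S^2F)^*\otimes L$ and $r=\binom{e+1}{2}$. We denote by $C_\rho\subset E$ the variety of
forms of rank at most $\rho$, so that $D_\rho(u)=u^{-1}(C_\rho)$.

\begin{proof}[Proof of Theorem \ref{sym}]
Let $Q$ be the universal quotient on the Grassmann bundle of rank $\rho$ quotients of
$F$. The total space of $(S^2Q)^*\otimes L$ is irreducible. It maps onto $C_\rho$, and
bijectively over the forms of rank exactly $\rho$. (For $\rho=0$ it is just $X$.) Hence
$C_\rho$ is irreducible of dimension $n+\rho(e-\rho)+\binom{\rho+1}{2}$, and its codimension in
$E$ is
$$\binom{e+1}{2}-\rho(e-\rho)-\binom{\rho+1}{2}=\binom{e-\rho+1}{2}.$$
The first assertion now follows from Corollary \ref{orbit}. If $X$ is normal, every
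connected finite \'etale cover of $X$ is irreducible, and the pull-back of $E$ to it is
$k$-ample. So the preimage of $D_\rho(u)$ in every such cover is connected, which is
the second assertion.
\end{proof}

\begin{corollary}
In Theorem \ref{sym}, put $\delta=n-\binom{e-\rho+1}{2}-k$. If $D_\rho(u)\setminus D_{\rho-1}(u)$ is
smooth and $\dim D_{\rho-1}(u)<\delta-1$, then $D_\rho(u)$ is irreducible.
\end{corollary}

\begin{proof}
By Theorem \ref{main}(3), the smooth variety $D_\rho(u)\setminus D_{\rho-1}(u)$ is connected,
hence irreducible. It is dense in $D_\rho(u)$, whose components have dimension at least
$\delta$.
\end{proof}

For the Lefschetz theorem we need a local computation over $\C$.

\begin{lemma}\label{stalk}
For $a,b\ge1$, let $S_{a,b}$ be the manifold of complex symmetric matrices of size $a+b$
and rank $a$. Then $S_{a,b}$ is connected, and $H^1(S_{a,b},\Q)=H^2(S_{a,b},\Q)=0$.
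\end{lemma}

\begin{proof}
The group $GL_{a+b}(\C)$ acts transitively, and a stabilizer retracts onto $O(a)\times
U(b)$. The map $\pi_1(U(b))\to\pi_1(GL_{a+b}(\C))$ is bijective, and the map from
$\pi_1(SO(a))$ is zero. The homotopy sequence gives $\pi_1(S_{a,b})=\Z/2$ and
$\pi_2(S_{a,b})=\pi_1(SO(a))$, where $\Z/2$ acts through conjugation by a reflection.
Thus $H^1(S_{a,b},\Q)=0$, and
$$H^2(S_{a,b},\Q)=\Hom\bigl(\pi_1(SO(a)),\Q\bigr)^{\Z/2}.$$
The group $\pi_1(SO(a))$ is finite unless $a=2$, and in that case a reflection acts by
$-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lef}]
We write $C=C_\rho$, $C^\circ=C^\circ_\rho$ and $D=D_\rho(u)$, and we identify $D$ with $C\cap u(X)$. The
manifold $C^\circ$ has dimension $m=r+k+\delta$.

\textbf{(1)} Let $\nu:C^\circ\to C$ be the inclusion. Consider a form of rank $\rho-a$ with $a\ge1$,
and put $b=e-\rho$. Splitting off a nondegenerate block, we see that near this form
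the pair $(C,C^\circ)$ is the product of a manifold and the pair of cones
$(\overline{S_{a,b}},S_{a,b})$. So the stalk of $R^i\nu_*\Q$ is $H^i(S_{a,b},\Q)$. By Lemma
\ref{stalk}, the cone of $\Q_C\to\nu_*\Q$ has no cohomology sheaves in degrees at most $2$.
Hence for $i\le2$ the vertical maps in the commutative diagram
$$\begin{array}{ccc}
H^i(C,\Q)&\longrightarrow&H^i(D,\Q)\\
\downarrow&&\downarrow\\
H^i(C,\nu_*\Q)&\longrightarrow&H^i(D,(\nu_*\Q)|_D)
\end{array}$$
are bijective. The lower map is bijective for $i<\delta$, by Theorem \ref{van} applied to
the direct image of $\Q_{C^\circ}[m]$ in $E$. Finally, $C$ retracts onto the zero section,
so $H^i(C,\Q)=H^i(X,\Q)$, and the upper map is the restriction from $X$ to $D$.

\textbf{(2)} The set $E\setminus C_{\rho-1}$ is a neighborhood of $u(X)$ in which $C^\circ$ is closed.
Apply Corollary \ref{lci} to the inclusion of $C^\circ$ in $E$.
\end{proof}

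\begin{remark}
Apart from the surjectivity on \'etale fundamental groups, the results above are
homological. We do not prove the analogue of Corollary \ref{lci} for homotopy
groups.
\end{remark}

\begin{example}\label{sharp}
Let $0<\rho<e$ and $c=\binom{e-\rho+1}{2}$, and let $u$ be a general symmetric $e\times e$ matrix
of linear forms on $\P^c$ over $\C$. The projective variety of symmetric matrices of rank
at most $\rho$ is nondegenerate of positive codimension, so its degree is at least $2$.
Hence $D_\rho(u)$ is a finite set with at least two points. After pull-back to
$\P^c\times\P^k$, the bundle is $k$-ample, $n=c+k$, and the degeneracy locus is
disconnected. So the bound in Theorem \ref{sym} cannot be lowered.

The first case beyond the bound of \cite{HT} is $e=3$, $\rho=1$ and $n=4$. Here $u$ defines
a family of plane conics over a fourfold. Theorem \ref{sym} says that if $(S^2F)^*\otimes L$
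is ample, then the points over which the conic is a double line or the whole
plane form a nonempty connected set.
\end{example}

\end{document}
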